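# Bounded cohomology and acylindrical hyperbolicity of arbitrary subgroups of Out(Fₙ)

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hamenstädt proved that $H^2_b(\Gamma,\ell^p(\Gamma))$ is infinite dimensional if $\Gamma\le\mathrm{Out}(F_n)$ contains a fully irreducible element and is not virtually abelian. We determine exactly which subgroups of $\mathrm{Out}(F_n)$ satisfy this conclusion. For every subgroup we also find the first degree, if there is one, in which $H_b^*(\Gamma,\ell^p(\Gamma))$ is nonzero. The main step is a structure theorem: virtually and modulo an abelian normal subgroup, every subgroup of $\mathrm{Out}(F_n)$ is a subdirect product of finitely many acylindrically hyperbolic groups.

## 1. Introduction

### Previous results

Let $\Gamma\le \mathrm{Out}(F_n)$ contain a fully irreducible element and not be virtually abelian. Hamenstädt [Ha] proved that $\dim H^2_b(\Gamma,\ell^p(\Gamma))=\infty$ for $1<p<\infty$. By Bestvina–Feighn [BF] and Osin [Os], such a group is acylindrically hyperbolic. For all acylindrically hyperbolic groups, Hull–Osin [HO] proved the same conclusion for $1\le p<\infty$. Bestvina–Bromberg–Fujiwara [BBF] treated uniformly convex coefficients, and Frigerio–Pozzetti–Sisto [FPS] treated $H^3_b(\Gamma,\mathbb R)$.

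Less is known without a fully irreducible element. Genevois–Horbez [GeH] proved acylindrical hyperbolicity for $\mathrm{Aut}(F_n)$ and for subgroups containing suitable inner automorphisms. The best general result I know is due to Handel–Mosher [HM1]: a *finitely generated* subgroup of $\mathrm{Out}(F_n)$ is virtually abelian or has infinite-dimensional $H^2_b(\Gamma,\mathbb R)$.

That alternative fails for $\ell^p$ coefficients. An infinite amenable normal subgroup, or two commuting infinite normal subgroups, forces $H^2_b(\Gamma,\ell^p(\Gamma))=0$ (see [MS, Mo2]). We show that in $\mathrm{Out}(F_n)$ these are virtually the only obstructions.

### New results

For a free group $F$ of finite rank, let $\mathrm{IA}(F)$ be the kernel of the action of $\mathrm{Out}(F)$ on $H_1(F;\mathbb Z/3)$. It is torsion-free and has finite index. For $\Gamma\le\mathrm{Out}(F_n)$ put $\Gamma_0=\Gamma\cap \mathrm{IA}(F_n)$.

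Let $m(\Gamma)$ be the supremum of the integers $m$ for which $\Gamma_0$ has nontrivial normal subgroups $L_1,\dots,L_m$, not necessarily distinct, with $[L_i,L_j]=1$ for $i\ne j$. None of the following results assumes finite generation.

**Theorem A.** *Let $\Gamma\le \mathrm{Out}(F_n)$ be infinite, let $m=m(\Gamma)$, and let $1\le p<\infty$.*

1. *We have $m=\infty$ if and only if $\Gamma$ has an infinite abelian normal subgroup. In that case $H^d_b(\Gamma,\ell^p(\Gamma))=0$ for all $d$.*
2. *If $m<\infty$, then $H^d_b(\Gamma,\ell^p(\Gamma))=0$ for $d<2m$, and $H^{2m}_b(\Gamma,\ell^p(\Gamma))$ is infinite dimensional.*
3. *We have $m=1$ if and only if $\Gamma_0$ is acylindrically hyperbolic.*

So Hamenstädt's conclusion holds for an infinite $\Gamma$ **if and only if** every nontrivial normal subgroup of $\Gamma_0$ has trivial centralizer in $\Gamma_0$. Every finite value of $m$ occurs, for example for $(F_2)^m\le\mathrm{Aut}(F_{2m})\le \mathrm{Out}(F_{2m+1})$.

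**Theorem B.** *Let $\Gamma\le\mathrm{Out}(F_n)$. The amenable radical $Z$ of $\Gamma_0$ is abelian. There are acylindrically hyperbolic groups $Q_1,\dots,Q_s$ $(s\ge0)$ without nontrivial finite normal subgroups, and infinite normal subgroups $N_i\lhd Q_i$, such that*
$$N_1\times\dots\times N_s\ \le\ \Gamma_0/Z\ \le\ Q_1\times\dots\times Q_s$$
*and $\Gamma_0$ maps onto each $Q_i$.*

**Corollary C.** *If $\Gamma\le\mathrm{Out}(F_n)$ is not virtually abelian, then $\Gamma_0$ has an acylindrically hyperbolic quotient and $\Gamma$ is SQ-universal. Moreover, $H^2_b(\Gamma,\mathbb R)$ and $H^3_b(\Gamma_0,\mathbb R)$ are infinite dimensional.*

To my knowledge, Theorems A and B are new even for finitely generated subgroups. Corollary C removes finite generation from the Handel–Mosher theorem. Its first sentence is the analogue of a theorem of Dahmani–Guirardel–Osin [DGO] for mapping class groups.

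### Method

We use the action on a relative free factor graph, as studied by Guirardel–Horbez [GH1, GH2]. Relative Outer space is not locally compact, and coarse stabilizers of long segments in this graph can be infinite. The new idea is that these stabilizers are *noetherian* for a Zariski-type topology, and that this property can replace finiteness.

Section 2 gives an abstract criterion, and Section 3 verifies it. Section 4 controls the resulting kernel. Section 5 handles subgroups of $\mathrm{Aut}(F)$. Sections 6 and 7 prove the theorems.

## 2. A criterion for acylindrically hyperbolic quotients

A topological space is *noetherian* if descending chains of closed sets stabilize. A nonempty subset is *irreducible* if, whenever it is covered by two closed sets, it lies in one of them. A noetherian space is a finite union of irreducible sets. Closures and directed unions of irreducible sets are irreducible.

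**Theorem 2.1.** *Let $\Gamma$ act on a connected hyperbolic graph $X$ with base vertex $x$. Suppose $\Gamma$ has a topology in which left and right translations are homeomorphisms, and a family of subsets, called small, with the following properties.*

- **(S1)** *Finite sets are small. Subsets, finite unions, products $BB'$ and closures of small sets are small.*
- **(S2)** *Every small set $B$ is noetherian, and $Bx$ is bounded.*
- **(S3)** *For every loxodromic $\phi\in\Gamma$ and $r\geq0$ there is $L\ge0$ such that the elements moving both $\phi^Lx$ and $\phi^{-L}x$ by at most $r$ form a small set.*

*If $\Gamma$ contains a loxodromic element, then it has a small irreducible normal subgroup $K$ such that $\Gamma/K$ is virtually cyclic or acylindrically hyperbolic.*

Note that (S1)–(S3) pass to subgroups with the induced topology.

For a loxodromic $\phi$, let $\phi^\pm\in\partial X$ be its fixed points, and let $E(\phi)\le \Gamma$ be the subgroup fixing both. We use the following standard facts about a $\delta$-hyperbolic graph, which need not be locally finite (see [DSU] for background).

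- **(H1)** An isometry moving both ends of a geodesic by at most $r$ moves all its points by at most a constant depending on $r$ and $\delta$.
- **(H2)** A group with bounded orbits has an orbit whose diameter is bounded in terms of $\delta$.
- **(H3)** If $g$ fixes $\phi^+$, then $\sup_{j\ge0}d(g\phi^jx,\phi^jx)$ is bounded in terms of $\phi$ and $d(gx,x)$. Also, $E(\phi)x$ lies in a bounded neighbourhood of $\langle\phi\rangle x$.
- **(H4)** If $\Gamma$ has two loxodromics with disjoint fixed pairs, then the pairs $(\psi^+,\psi^-)$ of its loxodromics are dense in the square of its limit set.

*Proof of Theorem 2.1.* Put
$$C_M(\phi,r)=\{g\in\Gamma: d(g\phi^jx,\phi^jx)\le r\text{ for all }|j|\le M\}.$$

**Step 1.** *For each loxodromic $\phi$ and each $r$, there are $M$ and a small closed set $D$ with $C_M(\phi,r)\subset D\subset E(\phi)$.*

Let $B$ be the closure of the small set in (S3), and put $D=\bigcap_{j\in\mathbb Z}\phi^jB\phi^{-j}$. Since $Bx$ is bounded, each element of $D$ moves all the points $\phi^jx$ a bounded distance. Hence $D\subset E(\phi)$. Since $B$ is noetherian, $D=\bigcap_{|j|\le J}\phi^jB\phi^{-j}$ for some $J$. Take $M=J+L$.

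**Step 2.** *There is a largest small irreducible subset $E^0(\phi)$ of $E(\phi)$ containing $1$. It is a closed subgroup, and every small subset of $E(\phi)$ lies in finitely many of its cosets.*

We imitate the construction of the identity component of an algebraic group. By (H3) and Step 1, we have $E(\phi)=\bigcup_j\phi^jD$ for some small closed $D$. By (S2), a small set meets only finitely many of the sets $\phi^jD$.

Let $\mathcal I$ be the family of small irreducible subsets of $E(\phi)$ containing $1$. Each member lies in a single $\phi^jD$, and only finitely many $\phi^jD$ contain $1$. So the union $E^0$ of all members of $\mathcal I$ lies in a small closed subset of $E(\phi)$.

The family $\mathcal I$ is closed under products. Indeed, suppose $II'\subset V_1\cup V_2$ with $V_1,V_2$ closed. Each $aI'$ with $a\in I$ lies in one $V_i$. So $I$ is covered by the two closed sets $\bigcap_{b\in I'}V_ib^{-1}$, and hence lies in one of them.

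It follows that $\mathcal I$ is directed. Thus $E^0$ and its closure belong to $\mathcal I$, so $E^0$ is closed and $E^0E^0\subset E^0$. If $I\subset E(\phi)$ is small and irreducible and $g\in I$, then $g^{-1}I\subset E^0$. Taking $I=E^0$ shows that $E^0$ is a subgroup. The last assertion follows because a small set is a finite union of irreducible sets.

The group $E^0(\phi)$ depends only on $\{\phi^+,\phi^-\}$, and $E^0(g\phi g^{-1})=gE^0(\phi)g^{-1}$.

**Step 3.** *The elementary case.*

Suppose $\Gamma$ preserves $\{\phi^+,\phi^-\}$. Then $K=E^0(\phi)$ is normal, and $\langle\phi\rangle K$ has finite index by Step 2. So $\Gamma/K$ is virtually cyclic.

Otherwise some conjugate $\phi'$ of $\phi$ has a different fixed pair. The two pairs are disjoint. For if $\phi'$ fixed, say, $\phi^+$, then (H3) and Step 1 would give $\phi^{-M}\phi'\phi^M\in E(\phi)$ for some $M$, and so $\phi'\in E(\phi)$. We may therefore assume that (H4) applies.

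**Step 4.** *For any loxodromics $\phi_1,\phi_2$ there is a loxodromic $\psi$ with $E^0(\psi)\subset E^0(\phi_1)\cap E^0(\phi_2)$.*

After possibly inverting $\phi_2$, we have $\phi_1^+\ne\phi_2^+$. The two rays $(\phi_i^jx)_{j\ge0}$ then form a quasigeodesic. So there is a constant $c$ with the following property. For every $M$ there are open neighbourhoods $U_i$ of $\phi_i^+$ in $X\cup\partial X$ such that every geodesic segment from $U_1$ to $U_2$ passes within $c$ of $\phi_i^jx$, for $i=1,2$ and $0\le j\le 2M$.

By (H4), choose $\psi$ with $\psi^+\in U_1$ and $\psi^-\in U_2$, and put $H=E^0(\psi)$. Choose an orbit $Hy$ as in (H2). Since $\psi$ normalizes $H$, all the orbits $H\psi^ty$ have the same diameter. By (H1), $H$ moves every point of $[\psi^{-t}y,\psi^ty]$ by at most some $c'=c'(\delta)$. Taking $t$ large gives
$$\phi_i^{-M}H\phi_i^M\subset C_M(\phi_i,c'+2c)\qquad(i=1,2).$$
The number $c'+2c$ does not depend on $M$. So we can choose $M$ beforehand, by Step 1, to ensure $H\subset E(\phi_i)$. As $H$ is small and irreducible, $H\subset E^0(\phi_i)$.

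**Step 5.** *Conclusion.*

By noetherianity, the family of closed subgroups $E^0(\phi)$ has a minimal member $K=E^0(\psi)$. By Step 4 it is contained in every member, so it is normal.

Let $X'$ be the subgraph spanned by the vertices within $2\delta+1$ of geodesics joining points of $\Gamma x$. It is connected, $\Gamma$-invariant and quasi-isometrically embedded, so it is hyperbolic. By normality and (H1), the $K$-orbits in $X'$ have uniformly bounded diameter. Hence $X'\to X'/K$ is a quasi-isometry. So $\Gamma/K$ acts on the hyperbolic graph $X'/K$ with two independent loxodromics, and is not virtually cyclic.

Fix $r$. Suppose $gK$ moves the images of $\psi^{\pm M}x$ by at most $r$. By (H1) and the Morse lemma, $g\in C_M(\psi,r')$ with $r'$ independent of $M$. For large $M$, Steps 1 and 2 leave only finitely many possibilities for $gK$. Thus $\psi K$ is a loxodromic WPD element. A group that has such an element and is not virtually cyclic is acylindrically hyperbolic [Os, Theorem 1.2]. ∎

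## 3. The relative free factor graph

### 3.1. Background

Let $F=A_1*\dots*A_k*\langle t_1,\dots,t_l\rangle$ be a free group of finite rank, with all $A_i\neq1$. Put $\mathcal F=\{[A_1],\dots,[A_k]\}$. In Sections 3 and 4 we assume that $\mathcal F$ is *nonsporadic*: either $k+l\ge3$, or $(k,l)=(0,2)$. Let $G=\mathrm{Out}(F,\mathcal F)$ be the group of outer automorphisms preserving each conjugacy class $[A_i]$.

Elements and subgroups conjugate into some $A_i$ are *peripheral*. A *free splitting* is a nontrivial minimal simplicial $F$-tree with trivial edge stabilizers in which each $A_i$ is elliptic. A *proper relative free factor* is a nontrivial, nonperipheral vertex stabilizer of a free splitting. An element is *simple* if it is elliptic in some free splitting.

A *Grushko tree* is a metric free splitting whose nontrivial vertex stabilizers are peripheral. These trees form the relative Outer space $\mathcal O$. Its closure $\overline{\mathcal O}$ in the equivariant Gromov–Hausdorff topology is projectively compact. Arc stabilizers of trees in $\overline{\mathcal O}$ are trivial, or cyclic and nonperipheral (see [GH2, §1]).

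We write $\|w\|_T$ for translation length, with the convention $\|g(w)\|_{gT}=\|w\|_T$.

The *relative free factor graph* $X$ has the free splittings as vertices. Two are adjacent if they have a common refinement or a common nonperipheral elliptic element. We use the following results.

**(F1)** [GH2, §2 and Theorems 1, 5] The graph $X$ is hyperbolic. Every subgroup of $G$, finitely generated or not, contains a loxodromic element or virtually preserves the conjugacy class of a proper relative free factor.

**(F2)** [GH2, Theorem 3] The boundary $\partial X$ is the set of equivalence classes of *arational* trees in $\overline{\mathcal O}$. If $Y_i\in\mathcal O$ converge to $T\in\overline{\mathcal O}$, and their images in $X$ converge to $\xi\in\partial X$, then $T$ is arational and represents $\xi$. Arational trees have dense orbits (see [GH1]).

**(F3)** [GH1, Theorem 3″] Let $\partial(F,\mathcal F)$ be the set of ends and infinite-valence vertices of a Grushko tree, with the topology generated by half-trees. A *leaf* is a pair of distinct points of this space. It is *simple* if it is a limit of axes of nonperipheral simple elements. It is *dual* to $T$ if, for every $\varepsilon>0$, it is a limit of axes of nonperipheral elements of $T$-length at most $\varepsilon$. Two arational trees with a common simple dual leaf are equivalent.

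**(F4)** [GJLL, Lemma 3.1] Let $Y\in\mathcal O$ and $y\in Y$, and write $|u|=d(y,uy)$. If $uv$ is a reduced product in a basis $\mathcal B$ of $F$, then $|uv|\ge|u|+|v|-2\sum_{b\in\mathcal B}|b|$.

**(F5)** [LL, §2] If $T\in\overline{\mathcal O}$ has dense orbits and $\theta>0$, there are a basis $\mathcal B$ of $F$ and $y\in T$ with $\sum_{b\in\mathcal B}d(y,by)<\theta$.

Fix the Grushko tree $S$ with unit edge lengths described as follows. It has a vertex $o$ with trivial stabilizer and vertices $v_i$ with stabilizer $A_i$. Its edge orbits are represented by $[o,v_i]$ and $[o,t_jo]$. Let $x\in X$ be the corresponding vertex.

### 3.2. Small sets and the topology

Call $B\subset G$ *small* if $\sup_{g\in B}\|g(w)\|_S<\infty$ for every simple $w$. Give $G$ the coarsest topology in which all the sets
$$\{g\in G:\|hg(w)\|_S\le c\}\qquad(h\in G,\ w\in F,\ c\in\mathbb R)$$
are closed. Left and right translations permute these sets, so they are homeomorphisms.

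Let $\mathcal A$ be a basis of $F$ consisting of $t_1,\dots,t_l$ and bases of the $A_i$.

**Lemma 3.1.** *If $B$ is small, there is $R$ such that every $g\in B$ satisfies:*

1. *some representative $\Phi$ of $g$ has $d_S(o,\Phi(a)o)\le R$ for all $a\in\mathcal A$;*
2. *$\|g(w)\|_S\le R\|w\|_S$ for all $w\in F$;*
3. *$d_X(x,gx)\le R(k+l)$.*

*Proof.* Since $\mathcal F$ is nonsporadic, the elements $a$ and $ab$ are simple for $a,b\in\mathcal A$. Let $c$ bound the $S$-lengths of their images under $B$.

Let $\Phi$ represent $g\in B$. The characteristic subtrees of $\Phi(a)$ and $\Phi(b)$ are at distance at most $\|\Phi(ab)\|_S/2$. By Helly's property, the closed $c$-neighbourhoods of all these subtrees have a common point. Each $\Phi(a)$ moves this point by at most $3c$. Composing $\Phi$ with an inner automorphism gives (1), with $R=3c+2$.

The vertex fixed by $\Phi(A_i)$ is the midpoint of $[o,\Phi(a)o]$ for any $a\in\mathcal A\cap A_i$. So there is a $\Phi$-equivariant map $S\to S$ that fixes $o$ and sends each edge to a path of length between $1$ and $R$. This gives (2).

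View this map as an equivariant map $S\to g^{-1}S$. After subdivision it is simplicial, and its domain has at most $R(k+l)$ edge orbits. Since $F$ acts freely on the edges of the target, each Stallings fold identifies two distinct edge orbits. So the map is a composition of at most $R(k+l)$ folds. The minimal subtrees of consecutive trees in this sequence are free splittings with a common refinement, obtained by folding halfway. This gives (3). ∎

Part (2) shows that products of small sets are small. The rest of (S1) is immediate from the definitions. Part (3) and the next lemma give (S2).

**Lemma 3.2.** *Small sets are noetherian.*

*Proof.* Embed $F$ in $\mathrm{SL}_2(\mathbb Z)$, and give $F^q$ the topology induced by the Zariski topology of $\mathrm{SL}_2^q$. It is noetherian, and word equations with constants in $F$ define closed sets. (This observation is due to Guba [Gu].)

An element $u$ with $d_S(o,uo)\le R$ is a product of at most $R$ factors, each of which is some $t_j^{\pm1}$ or lies in some $A_i$. By Lemma 3.1(1), a small set is therefore covered by the images of finitely many maps $\pi:P'\to G$ of the following form.

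- The set $P'$ lies in a product $P=A_{i_1}\times\dots\times A_{i_q}\subset F^q$.
- For $s\in P'$, the class $\pi(s)$ is represented by $a\mapsto u_a(s)$ for $a\in\mathcal A$. Here each $u_a$ is a fixed word in the coordinates of $s$ and constants.

A finite union of continuous images of noetherian spaces is noetherian. So it suffices to show that $\pi$ is continuous. Now $\|h\pi(s)(w)\|_S=\|u(s)\|_Y$, where $Y=h^{-1}S$ and $u$ is a fixed word with constants. We must show that $\{s\in P:\|u(s)\|_Y\le c\}$ is closed.

Fix a vertex $y\in Y$. To a constant $b$ in $u$, associate the path $[y,by]$. To a letter $s_j^{\pm1}$, associate the path $[y,v]\cdot s_j^{\pm1}[v,y]$, where $v$ is the vertex of $Y$ fixed by $A_{i_j}$. Translate these paths by the prefixes of $u$ and concatenate them. This gives an edge path
$$u_1(s)e_1,\ \dots,\ u_M(s)e_M$$
from $y$ to $u(s)y$. The number $M$, the edges $e_i$ and the words $u_i$ do not depend on $s$.

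In a tree, the distance between the ends of a path is the number of edges crossed an odd number of times. So $d(y,u(s)y)\le c$ if and only if there are at least $(M-c)/2$ disjoint pairs of indices $\{i,j\}$ with $u_i(s)e_i=u_j(s)e_j$ as unoriented edges. Since $F$ acts freely on edges, each such equality is either impossible or equivalent to one word equation. Hence $\{s:d(y,u(s)y)\le c\}$ is closed, for every word $u$ and every $c$.

Finally, $d(y,u(s)y)\le M$ for all $s$. Therefore $\|u(s)\|_Y\le c$ if and only if $d(y,u(s)^jy)\le jc+M$ for all $j\ge1$. This is an intersection of closed conditions. ∎

### 3.3. Verification of (S3)

We prove a relative form of the positivity property behind Hamenstädt's lines of minima. The length pairing with currents is not continuous in the relative setting [GH1]. We use instead a direct estimate in the spirit of [KL].

Let $\partial^2F$ be the space of oriented lines of $F$. Call a line *$T$-null* if each of its neighbourhoods contains axes of nontrivial elements of arbitrarily small $T$-length. For $w\neq1$ not a proper power, let $\eta_w(V)$ be the number of translates of the oriented axis of $w$ that lie in $V\subset\partial^2F$.

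**Lemma 3.3.** *Let $Y_i\in\mathcal O$ converge to a tree $T$ with dense orbits, and let $\lambda$ be a line that is not $T$-null. There are a neighbourhood $V$ of $\lambda$, a constant $c>0$ and an index $i_0$ such that $\|w\|_{Y_i}\ge c\,\eta_w(V)$ for all $i\ge i_0$ and all $w\ne1$ that are not proper powers.*

*Proof.* Choose $\theta>0$ and a neighbourhood $V_0$ of $\lambda$ such that every element with axis in $V_0$ has $T$-length at least $10\theta$. Take $\mathcal B$ and $y$ from (F5). In the Cayley tree of $\mathcal B$, choose a nondegenerate oriented segment of $\lambda$ such that the set $V$ of lines containing it lies in $V_0$. Let $z$ be its label and $q$ its length.

Since $F$ has rank at least two, there is a letter $b\in\mathcal B^{\pm1}$ such that the word $zb$ is reduced and cyclically reduced. A conjugate of $zb$ has its axis in $V$. Hence
$$d(y,zy)\ge\|zb\|_T-d(y,by)>9\theta.$$
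For large $i$, there is therefore $y_i\in Y_i$ such that $|u|_i=d(y_i,uy_i)$ satisfies $|z|_i>9\theta$ and $\sum_{b\in\mathcal B}|b|_i<\theta$. By (F4), a reduced word $u$ containing $t$ disjoint copies of $z$ has
$$|u|_i\ge9\theta t-4\theta t=5\theta t.$$

We may assume $w$ is cyclically reduced. Then $w^j$ contains at least $(j-q)\eta_w(V)$ copies of $z$, and at least a fraction $1/q$ of them can be chosen disjoint. Dividing by $j$ and letting $j\to\infty$ gives $\|w\|_{Y_i}\ge5\theta\,\eta_w(V)/q$. ∎

**Proposition 3.4.** *Let $Y_i^+,Y_i^-\in\mathcal O$ converge to inequivalent arational trees $T^+,T^-$. There are $C$ and $i_0$ such that, for all $i\ge i_0$ and all simple $w$,*
$$\|w\|_S\le C\big(\|w\|_{Y_i^+}+\|w\|_{Y_i^-}\big).$$

*Proof.* Blow up the peripheral vertices of $S$ to Cayley trees. This gives a free cocompact $F$-tree $\widehat S$ that collapses onto $S$. Choose representatives of the $k+l$ orbits of uncollapsed edges. Let $\Omega\subset\partial^2F$ be the compact open set of lines crossing at least one of them. For $w\ne 1$ not a proper power,
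$$\|w\|_S\le(k+l)\,\eta_w(\Omega).$$

Let $\Lambda$ be the intersection of $\Omega$ with the closure of the set of axes of simple elements. It is compact.

The collapse induces a map $\partial F\to\partial(F,\mathcal F)$, which is continuous because preimages of half-trees are open. It sends lines in $\Omega$ to leaves. Axes in $\Omega$ belong to nonperipheral elements, and are sent to the axes of those elements. Since $\Omega$ is open, a line of $\Lambda$ that is both $T^+$-null and $T^-$-null would map to a common simple dual leaf. By (F3), there is no such line.

So finitely many neighbourhoods $V_j$ from Lemma 3.3, each for one of the two sequences, cover $\Lambda$. If $w$ is simple and not a proper power, then $\eta_w(\Omega)\le\sum_j\eta_w(V_j)$, and the inequality follows. The general case follows because roots of simple elements are simple. ∎

**Proposition 3.5.** *The action of $G$ on $X$ satisfies (S1)–(S3).*

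*Proof.* Only (S3) remains. Suppose it fails for $\phi$ and $r$. Then for each $L$ there are a simple $w_L$ and an element $g_L$, moving both $\phi^{\pm L}x$ by at most $r$, such that
$$\|g_L(w_L)\|_S>L\big(\|w_L\|_{\phi^LS}+\|w_L\|_{\phi^{-L}S}\big).$$
Put $u_L=g_L(w_L)$ and $S_L^\pm=g_L\phi^{\pm L}S$. Then $u_L$ is simple and
$$\|u_L\|_S>L\big(\|u_L\|_{S_L^+}+\|u_L\|_{S_L^-}\big).\tag{$*$}$$

The images of $S_L^\pm$ in $X$ converge to $\phi^\pm$. Along a subsequence, suitable rescalings $c_L^\pm S_L^\pm$ converge to trees $T^\pm\in\overline{\mathcal O}$. By (F2), these are arational and inequivalent. The scalars $c_L^\pm$ are bounded above, because a fixed nonperipheral element has length at least $1$ in every $S_L^\pm$. Now $(*)$ contradicts Proposition 3.4. ∎

In particular, Step 1 of Theorem 2.1 shows that every loxodromic element of $G$ on $X$ is WWPD in the sense of [HM4].

## 4. Small normal subgroups

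Nontrivial free factors are self-normalizing, so there are restriction homomorphisms $G\to\mathrm{Out}(A_i)$.

**Proposition 4.1.** *Let $\Gamma\le G\cap\mathrm{IA}(F)$ contain a loxodromic element, and let $K\lhd\Gamma$ be small and irreducible. Then $M=\ker\big(K\to\prod_i\mathrm{Out}(A_i)\big)$ is abelian.*

*Proof.* Let $\widetilde K\lhd\widetilde\Gamma$ be the preimages in $\mathrm{Aut}(F)$, and identify $F$ with $\mathrm{Inn}(F)$.

**Step 1.** *$K$ fixes a Grushko tree.*

Put $\ell(w)=\max_{g\in K}\|g(w)\|_S$, which is finite by Lemma 3.1. This function is $K$-invariant and integer valued, and it vanishes only on trivial and peripheral elements.

For each $w$, the maximum is attained on a nonempty open subset of $K$. By irreducibility, any finitely many of these subsets intersect. So $\ell$ is a pointwise limit of length functions of trees $g^{-1}S$ with $g\in K$. It is therefore the length function of a tree $Y\in\overline{\mathcal O}$.

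Since $\ell$ is integer valued, distances between branch points of $Y$ lie in $\frac12\mathbb Z$, so $Y$ is simplicial. Its nontrivial elliptic elements are peripheral. Hence its arc stabilizers are trivial and its nontrivial vertex stabilizers are peripheral. Thus $Y\in\mathcal O$. As the length function determines the tree [CM], the action of $F$ on $Y$ extends to $\widetilde K$. The extended action is faithful, because the action of $F$ is.

**Step 2.** *Edge stabilizers in $\widetilde K$ are complements to $F$.*

The group $K$ acts on the finite graph $Y/F$. It fixes the $k$ vertices with nontrivial group, and it acts trivially on $H_1(Y/F;\mathbb Z/3)$. Attach a loop at each of those vertices and extend the action by the identity. The new graph has rank $k+l\ge2$ and no vertex of valence one. An automorphism of such a graph that is trivial on mod $3$ homology is the identity.

So $K$ acts trivially on $Y/F$. Hence each edge stabilizer $\widetilde K_e$ is a *complement*, meaning a subgroup of $\widetilde K$ that maps isomorphically onto $K$.

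The stabilizer of a nonperipheral vertex meets $F$ trivially, so it equals $\widetilde K_e$ for each adjacent edge $e$. If $k=0$, all edge stabilizers therefore coincide, and $K=1$ by faithfulness. Assume from now on that $k\ge1$.

**Step 3.** *A $\widetilde\Gamma$-invariant tree.*

The following is a form of the tree of cylinders of Guirardel–Levitt [GuL]. Let $\mathcal P$ be the set of conjugates of the $A_i$. Let $\mathcal H$ be the set of complements that normalize at least two members of $\mathcal P$. Let $\Sigma$ be the bipartite graph on $\mathcal P\sqcup\mathcal H$ in which $H$ is joined to $A$ when $H$ normalizes $A$. This definition does not involve $Y$, so $\widetilde\Gamma$ acts on $\Sigma$ by conjugation.

We check that $\Sigma$ is a tree. A complement normalizes $A$ exactly when it fixes the vertex of $Y$ with $F$-stabilizer $A$. Thus each $H\in\mathcal H$ has a nondegenerate fixed subtree $Y_H$.

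By minimality, each edge $e$ of $Y$ lies on a segment whose ends are peripheral vertices and whose interior vertices are not. By Step 2, $\widetilde K_e$ fixes this segment, so $\widetilde K_e\in\mathcal H$. It is the only complement fixing $e$.

The subtrees $Y_H$ therefore partition the edges of $Y$, and they meet only at peripheral vertices. The graph $\Sigma$ is the incidence graph of these subtrees with the peripheral vertices, so it is a tree.

**Step 4.** *Every edge of $\Sigma$ has nontrivial stabilizer in $F$.*

Suppose the edge $(A,H)$ has trivial stabilizer. Collapse all edges with nontrivial $F$-stabilizer. We obtain a $\widetilde\Gamma$-tree in which $F$ has trivial edge stabilizers and peripheral subgroups are elliptic.

The group $A$ fixes a vertex on one side of $(A,H)$, and another neighbour $A'$ of $H$ fixes a vertex on the other side. Neither group fixes this edge, so $F$ has no global fixed point. The minimal $F$-subtree is then a vertex of $X$ fixed by $\Gamma$. This is impossible, since $\Gamma$ contains a loxodromic.

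**Step 5.** *Conclusion.*

For $g\in M$ and $H\in\mathcal H$, let $g_H\in H$ be the lift of $g$. Consider an edge $(A,H)$, and let $C\le A$ be its nontrivial $F$-stabilizer. Since $[C,H]\subset F\cap H=1$, the automorphism $g_H$ fixes $C$ pointwise. By the definition of $M$, its restriction to $A$ is inner. So this restriction is conjugation by an element of the cyclic centralizer of $C$. Hence $g\mapsto g_H|_A$ has abelian image, and it is trivial if $A$ is cyclic.

Let $H,H'$ be adjacent to $A$, and put $\tau(g)=g_H^{-1}g_{H'}$. This element of $F$ normalizes $A$, so it lies in $A$. We claim that $\tau(g)=1$ for $g\in[M,M]$.

- If $A$ is not cyclic, then $\tau(g)$ centralizes $A$, so it is trivial.
- If $A$ is cyclic, then $\tau:M\to A$ is a homomorphism, so it vanishes on $[M,M]$.

As $\Sigma$ is connected, all the lifts $g_H$ of an element $g\in[M,M]$ coincide. This common lift fixes every edge of $Y$, so $g=1$. ∎

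## 5. Subgroups of Aut(A) containing inner automorphisms

**Proposition 5.1.** *Let $A$ be a free group of finite rank, and let $\Gamma\le\mathrm{Aut}(A)$. If $N=\Gamma\cap\mathrm{Inn}(A)$ is nonabelian, then $\Gamma$ has an acylindrically hyperbolic quotient into which $N$ injects.*

Let $R$ be a nonabelian free group of finite rank. Write $\overline{cv}(R)$ for the projectively compact space of nontrivial minimal very small $R$-trees. An element of $R$ is *filling* if it has positive length in all these trees. Filling elements exist [KL].

The next lemma is due to Genevois–Horbez. We derive this form of it from their criterion.

**Lemma 5.2.** *Let $w\in R$ be filling. If $Q\le\mathrm{Aut}(R)$ contains the conjugation $\mathrm{ad}_w$ and is not virtually cyclic, then $Q$ is acylindrically hyperbolic.*

*Proof.* By [GeH, Proposition 3.2], it suffices to find a minimal free simplicial $R$-tree $T$ with the properties below. Their further hypothesis, stable WPD, is automatic for a free action.

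1. The group $\langle\mathrm{ad}_w\rangle$ has finite index in $\{\Phi\in Q:\Phi(w)=w\}$.
2. The action on $T$ extends to the group generated by $\mathrm{Inn}(R)$ and $\{\Phi\in Q:\Phi(w)=w^{\pm1}\}$.
3. For each $w'\in Q\cdot w$ and $C\ge1$ there is $j$ with the following property. Suppose the axes of $w'$ and of a family of elements $u$ share a segment of length $j\|w'\|_T$. Then, for every $\Phi\in\mathrm{Aut}(R)$, the axes of $\Phi(w')$ and the $\Phi(u)$ share a segment of length $C\|\Phi(w')\|_T$.

Fix any minimal free simplicial $T$ and any filling $w'$. The optimal Lipschitz constant from $T$ to another such tree is a maximum of finitely many length ratios, taken over elements depending only on $T$ [FM]. By projective compactness, there is therefore $c$ such that every $\Phi\in\mathrm{Aut}(R)$ admits a $\Phi$-equivariant map $f:T\to T$ with Lipschitz constant at most $c\|\Phi(w')\|_T$.

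It follows that the stabilizer of $\{[w],[w^{-1}]\}$ in $\mathrm{Out}(R)$ is finite, which gives (1). By [Cu], this finite group fixes a free simplicial tree. Take it as $T$, which gives (2).

For (3), bounded backtracking [BFH1, Lemma 3.1] gives $c'$, independent of $\Phi$, such that $f$ maps the axis of each $u$ into the $c'\|\Phi(w')\|_T$-neighbourhood of the axis of $\Phi(u)$. Suppose all the given axes contain $[y,w'^jy]$. The points $f(y)$ and $f(w'^jy)$ are at distance at least $j\|\Phi(w')\|_T$. So the image axes share a segment of length at least $(j-2c')\|\Phi(w')\|_T$. ∎

*Proof of Proposition 5.1.* View $N$ as a $\Gamma$-invariant subgroup of $A$, and let $r$ be the rank of $A$. We need two facts.

(a) *A downward directed intersection of subgroups of $A$ of rank at most $r$ has rank at most $r$.* This goes back to Takahasi. Each finite connected subgraph of the Schreier graph of the intersection embeds in the Schreier graph of one of the subgroups, so it has rank at most $r$.

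(b) *If $T\in\overline{cv}(R)$, $y\in T$, and $H\le R$ has rank at most $r$, then the stabilizer $H_y$ has rank at most $r$.* This is clear if $H$ is cyclic or fixes $y$. Otherwise, let $T_H$ be the minimal subtree of $H$, or a fixed point if $H$ is elliptic. If $y\in T_H$, we use the theorem of Gaboriau–Levitt [GaL] that point stabilizers of a minimal small action of a free group have rank at most that of the group. If $y\notin T_H$, every finitely generated subgroup of $H_y$ fixes an arc from $y$ towards $T_H$. Then $H_y$ is abelian, hence cyclic.

By (a) and Zorn's lemma, there is a minimal $\Gamma$-invariant subgroup $R$ of rank at most $r$ with $N\le R\le A$.

We claim that $N$ fixes no point in any tree of $\overline{cv}(R)$. Otherwise, intersect all the point stabilizers that contain $N$, over all these trees. The result is a proper $\Gamma$-invariant subgroup of $R$ containing $N$. By (b), each finite intersection has rank at most $r$. By (a), so does the full intersection. This contradicts minimality.

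So $N$ contains a hyperbolic element for each $T\in\overline{cv}(R)$. Indeed, if not, each finitely generated nonabelian subgroup of $N$ would fix a point. That point is unique because arc stabilizers are cyclic, so $N$ would fix it too.

By projective compactness, some finitely generated nonabelian $N_0\le N$ contains a hyperbolic element for every $T\in\overline{cv}(R)$. Let $w$ be filling in $N_0$. The minimal $N_0$-subtree of each such $T$ lies in $\overline{cv}(N_0)$, so $w$ is filling in $R$.

Let $Q$ be the image of $\Gamma$ in $\mathrm{Aut}(R)$. As $R$ has trivial centre, $N$ injects into $Q$. In particular $Q$ is not virtually cyclic, and Lemma 5.2 applies. ∎

## 6. Proof of Theorem B

Call a group *good* if it has finitely many epimorphisms, possibly none, onto acylindrically hyperbolic groups such that the joint kernel is virtually solvable. Virtually solvable groups are closed under subgroups, finite products and extensions. This gives the following principle.

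> (†) If $\Gamma\to\Gamma_1\times\dots\times\Gamma_q$ has virtually solvable kernel, and the image of $\Gamma$ in each factor is good, then $\Gamma$ is good.

**Proposition 6.1.** *Every $\Gamma\le\mathrm{IA}(F)$ is good.*

*Proof.* We induct on the rank of $F$. The case of rank at most one is trivial.

Choose a proper free factor system $\mathcal F=\{[A_1],\dots,[A_k]\}$, possibly empty, that is maximal among those whose members are $\Gamma$-invariant. This is possible because chains of free factor systems have bounded length. Since $H_1(A_i;\mathbb Z/3)$ injects into $H_1(F;\mathbb Z/3)$, the image of $\Gamma$ in $\mathrm{Out}(A_i)$ lies in $\mathrm{IA}(A_i)$. It is good by induction.

*Case 1: $\mathcal F$ is nonsporadic.* A conjugacy class of free factors that is periodic under an element of $\mathrm{IA}(F)$ is fixed by that element [HM2, Part II, Theorem 3.1]. So if $\Gamma$ virtually preserved the class of a proper relative free factor $B$, it would preserve it. Then $[B]$, together with the $[A_i]$ not conjugate into $B$, would form a larger invariant proper system. This contradicts maximality.

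By (F1), $\Gamma$ therefore contains a loxodromic element. Theorem 2.1 and Proposition 3.5 give a small irreducible $K\lhd\Gamma$ with $\Gamma/K$ good. By Proposition 4.1, the map
$$\Gamma\to\Gamma/K\times\prod_i\mathrm{Out}(A_i)$$
has abelian kernel. Now apply (†).

*Case 2: $\mathcal F$ is sporadic.* Either $F=A*B$ and $\mathcal F=\{[A],[B]\}$, or $F=A*\langle t\rangle$ and $\mathcal F=\{[A]\}$. In the second situation put $B=tAt^{-1}$.

We use the standard lift to $\mathrm{Aut}(F)$, as in [HM1, Part II, §2]. The group $\Gamma$ preserves the Bass–Serre tree of the one-edge free splitting whose vertex groups are given by $\mathcal F$. It does not reverse the quotient edge, since $\Gamma\le\mathrm{IA}(F)$. So each element of $\Gamma$ has a unique representative fixing the edge between the vertices of $A$ and $B$.

Restricting these representatives gives a homomorphism $\Gamma\to\mathrm{Aut}(A)\times\mathrm{Aut}(B)$. In the first situation it is injective. In the second, an element of the kernel fixes $A$ pointwise and sends $t$ to $tz$ with $z$ central in $A$. So the kernel is abelian.

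Let $\Gamma_A$ be the image in $\mathrm{Aut}(A)$. Its image in $\mathrm{Out}(A)$ is good. If $\Gamma_A\cap\mathrm{Inn}(A)$ is abelian, then $\Gamma_A$ is good by (†). Otherwise Proposition 5.1 gives an acylindrically hyperbolic quotient $Q$ such that $\Gamma_A\to\mathrm{Out}(A)\times Q$ is injective, and again $\Gamma_A$ is good. The same holds for $B$, and (†) finishes the proof. ∎

We use two standard facts about an acylindrically hyperbolic group (see [DGO, §6.2], [Hu, §5], [Os, §7]). It has a maximal finite normal subgroup, and the quotient by that subgroup is acylindrically hyperbolic. If that subgroup is trivial, then every nontrivial normal subgroup is nonamenable and has trivial centralizer.

*Proof of Theorem B.* By Proposition 6.1, there are epimorphisms $\rho_i:\Gamma_0\to Q_i$, for $1\le i\le s$, with virtually solvable joint kernel $Z$. We may take each $Q_i$ acylindrically hyperbolic with no nontrivial finite normal subgroup. Choose such a family with $s$ minimal.

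Every amenable normal subgroup of $\Gamma_0$ has trivial image in each $Q_i$, so $Z$ is the amenable radical. Solvable subgroups of $\mathrm{Out}(F_n)$ are virtually abelian [BFH2], and virtually abelian subgroups of $\mathrm{IA}(F_n)$ are abelian [HM3]. So $Z$ is abelian.

Put $N_i=\rho_i\big(\bigcap_{j\ne i}\ker\rho_j\big)\lhd Q_i$. By minimality of $s$, this group is nontrivial, hence infinite. The image of $\Gamma_0$ in $\prod Q_i$ contains $\prod N_i$. ∎

## 7. Bounded cohomology

All groups in this section are countable. A *coefficient module* is the dual of a separable isometric Banach module. Thus $\ell^p(Q)$ is a separable coefficient module. Its predual $W(Q)$ is $\ell^{p/(p-1)}(Q)$ if $p>1$, and $c_0(Q)$ if $p=1$. We use four known results.

**(B1)** Induction [Mo1, §10.1] gives $H^*_b(\Gamma,\ell^p(\Gamma))\cong H^*_b(\Gamma_0,\ell^p(\Gamma_0))$, since $\Gamma_0$ has finite index.

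**(B2)** [Mo2, Theorem 1.9] Let $V$ be a separable coefficient module for $N=N_1\times\dots\times N_m$, with $V^{N_i}=0$ for all $i$. Then $H_b^d(N,V)=0$ for $d<2m$.

**(B3)** [BM, Ka] If $V$ is a separable coefficient module, then $H^2_b(N,V)$ is Hausdorff.

**(B4)** [HO] If $Q$ is acylindrically hyperbolic, then $H^2_b(Q,\ell^p(Q))\neq0$ for $1\le p<\infty$.

We also need the usual Hochschild–Serre argument.

**Lemma 7.1.** *Let $N\lhd Q$, and let $V$ be a coefficient $Q$-module with $H^j_b(N,V)=0$ for all $j<d$. Then $H^j_b(Q,V)=0$ for $j<d$, and restriction $H^d_b(Q,V)\to H^d_b(N,V)$ is injective.*

*Proof.* Consider the double complex $\ell^\infty\big((Q/N)^{a+1}\times Q^{b+1},V\big)^Q$. For fixed $b$ it resolves $\ell^\infty(Q^{b+1},V)^Q$. A contracting homotopy inserts the coset of the first $Q$-coordinate. So the total complex computes $H^*_b(Q,V)$.

For fixed $a$, it is an $\ell^\infty$-product of copies of the complex $\ell^\infty(Q^{\bullet+1},V)^N$, which computes $H_b^*(N,V)$. By the open mapping theorem, this product is exact in degrees below $d$. So the total cohomology vanishes below degree $d$. In degree $d$ it injects, by restriction, into the cohomology of the column $a=0$. ∎

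### Proof of Theorem A

Use the notation of Theorem B. By (B1), we may compute with $\Gamma_0$ and $V=\ell^p(\Gamma_0)$.

**The case $Z\neq1$.** The group $Z$ is torsion-free and characteristic in $\Gamma_0$. So $Z\ne1$ exactly when $\Gamma$ has an infinite abelian normal subgroup. In that case $m=\infty$, as we can take every $L_i$ equal to $Z$. Since $Z$ is amenable and $V^Z=0$, we have $H_b^*(Z,V)=0$. Lemma 7.1 gives $H_b^*(\Gamma_0,V)=0$.

**The value of $m$ when $Z=1$.** The subgroups $N_i$ show that $m\ge s$. Conversely, take pairwise commuting nontrivial normal subgroups of $\Gamma_0$. Each has nontrivial image in some $Q_i$. No two have nontrivial image in the same $Q_i$, because nontrivial normal subgroups of $Q_i$ have trivial centralizer. Thus $m=s<\infty$. This proves (1).

If $m=1$, then $\Gamma_0\cong Q_1$. Conversely, if the torsion-free group $\Gamma_0$ is acylindrically hyperbolic, the same centralizer property gives $m=1$. This proves (3).

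**Vanishing in (2).** Apply (B2) to $N=\prod N_i\lhd\Gamma_0$, and then Lemma 7.1.

**A nonzero class in degree $2m$.** By (B4), choose a bounded cocycle $c_i$ representing a nonzero class in $H^2_b(Q_i,\ell^p(Q_i))$. By (B2) with one factor and Lemma 7.1, its restriction to $N_i$ is a nonzero class.

The bounded cochain complex of $N_i$ with values in $\ell^p(Q_i)$ is dual to the chain complex $\ell^1(N_i^\bullet,W(Q_i))$. By (B3) and the closed range theorem, the coboundaries in degree two are exactly the cochains that annihilate all cycles. So there is a cycle $z_i\in\ell^1(N_i^2,W(Q_i))$ with $\langle c_i,z_i\rangle=1$.

Put $Q=\prod Q_i$. Tensor products of functions give bounded equivariant multilinear maps $\prod\ell^p(Q_i)\to\ell^p(Q)$ and $\prod W(Q_i)\to W(Q)$. Form the cross product $c=c_1\times\dots\times c_m$ and the shuffle product $z=z_1\times\dots\times z_m$.

Then $c$ is a bounded $2m$-cocycle on $Q$ with values in $\ell^p(Q)$, and $z$ is an $\ell^1$-cycle on $N$ with values in $W(Q)$. The Eilenberg–Zilber maps and homotopies are finite sums in each degree, hence bounded. So the usual product formula holds, and $\langle c,z\rangle=\pm1$.

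Since $N\le\Gamma_0\le Q$, we may regard $c$ and $z$ as a cocycle and a cycle on $\Gamma_0$. Decompose their coefficients along the cosets $\Gamma_0q\subset Q$. The pairing is the absolutely convergent sum of the contributions of these cosets, so one contribution is nonzero. This gives a bounded cocycle $c'$ with values in $\ell^p(\Gamma_0)$ and an $\ell^1$-cycle $z'$ with values in $W(\Gamma_0)$ such that $\langle c',z'\rangle=1$ after rescaling.

**Infinite dimension.** Right translations $R_\gamma$ of the coefficients commute with the left action, so they preserve cocycles and cycles. The function $f(\gamma)=\langle R_\gamma c',z'\rangle$ is a uniformly convergent sum of matrix coefficients of the regular representation. It therefore tends to zero at infinity, and $f(1)=1$.

Given $r$, choose $\gamma_1,\dots,\gamma_r$ in the infinite group $\Gamma_0$ with $|f(\gamma_i^{-1}\gamma_j)|<1/r$ for $i\ne j$. The matrix
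$$\langle R_{\gamma_j}c',R_{\gamma_i}z'\rangle=f(\gamma_i^{-1}\gamma_j)$$
is strictly diagonally dominant, hence invertible. So the $r$ classes $[R_{\gamma_j}c']$ are linearly independent. ∎

### Proof of Corollary C

Since $\Gamma_0$ is not abelian, Theorem B gives an epimorphism $\Gamma_0\to Q=Q_1$. Acylindrically hyperbolic groups are SQ-universal [DGO], so $\Gamma_0$ is SQ-universal. This property passes to finite-index overgroups [Ne].

The group $Q$ contains a hyperbolically embedded $F_2$ [DGO, Theorem 6.14]. Restriction $H^3_b(Q,\mathbb R)\to H^3_b(F_2,\mathbb R)$ is then onto [FPS], and its target is infinite dimensional [So]. The inclusion $F_2\to Q$ lifts to $\Gamma_0$, so this surjection factors through $H^3_b(\Gamma_0,\mathbb R)$.

For degree two we use the Global WWPD Theorem of [HM4], in the following form. Let $\Gamma_0$ act on a hyperbolic graph, and consider all the actions obtained by precomposing with conjugation by an element of $\Gamma$. Suppose there is a rank two free subgroup of $\Gamma_0$ such that, in each of these actions, its orbit map is a quasi-isometric embedding and its nontrivial elements are WWPD. Then $H^2_b(\Gamma,\mathbb R)$ is infinite dimensional.

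Let $\Gamma_0$ act through a nonelementary acylindrical action of $Q$ on a hyperbolic Cayley graph [Os]. Up to conjugacy there are finitely many twisted actions. Each is nonelementary. In each, all loxodromics are WWPD, because WPD elements pull back to WWPD elements under epimorphisms [HM4, §2].

Choose a symmetric finitely supported probability measure on $\Gamma_0$ that is nonelementary for all these actions. By [TT, Theorem 1.2], for each action, two independent random walks generate a quasi-isometrically embedded free group of rank two with probability tending to one. So a single pair works for all the actions, and the theorem applies. ∎
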